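# Axisymmetric Navier–Stokes singularities are of Type II in every velocity component

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an axisymmetric Navier–Stokes flow cannot blow up if any one of the components $u_r,u_\theta,u_z$ obeys a Type I bound $M(T-t)^{-1/2}$, or if the axial vorticity obeys $|\omega_z|\le M(T-t)^{-1}$. The constant $M$ is arbitrary, and nothing is assumed about the other components. The bound is needed only in an arbitrarily thin paraboloid $r<\eta\sqrt{T-t}$ around the axis.

## 1. Results

Throughout, $u=u_re_r+u_\theta e_\theta+u_ze_z$ is an axisymmetric suitable weak solution of
$$\partial_tu+u\cdot\nabla u-\Delta u+\nabla\pi=0,\qquad \operatorname{div}u=0\qquad\text{in }B_1\times(-1,0),$$
with $\pi\in L^{3/2}$, which is smooth for $t<0$. We write $\omega=\operatorname{curl}u$. The origin is *regular* if $u$ is bounded in some $B_\delta\times(-\delta^2,0)$. A first singularity of a smooth finite-energy axisymmetric flow in $\mathbb R^3$ lies on the axis [2], so it fits this setting after translation and scaling.

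### Previous results

* Chen–Strain–Tsai–Yau [3] and Koch–Nadirashvili–Seregin–Šverák [7] excluded blow-up under the Type I bound $|u|\le M|t|^{-1/2}$. Seregin–Šverák [11] needed this bound only for the pair $(u_r,u_z)$.
* Q. S. Zhang [14] recently needed only $u_r\ge -M|t|^{-1/2}$, on all of $\mathbb R^3$.
* Constantin–Ignatova–Vicol [5, Theorem 1.2] proved regularity when both $|u|\le M\ell/|t|$ and $|\nabla^2u|\le M/(|t|\ell)$, for an "Euler length" $\ell(t)\gg|t|^{1/2}$. These bounds imply $|\omega|\le C/|t|$ locally.
* For the swirl alone, Chen–Fang–Zhang [4] proved criteria of Serrin type, which the Type I rate misses by a logarithm. Regularity also follows from $|ru_\theta|\le c|\log r|^{-k}$, with $k=2$ (Lei–Zhang [8]), $k=3/2$ (Wei [13]) and $k=5/4$ (Palasek [10]). These conditions force $ru_\theta\to0$ where $r\sim|t|^{1/2}$. A Type I swirl may have arbitrarily large circulation there.

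To my knowledge, it was open whether blow-up is excluded by a Type I bound with a large constant on $u_\theta$ alone, on $u_z$ alone, or even on the whole vorticity. We settle all three questions.

### New results

Put $P_\eta(t)=\{x\in B_1: r<\eta|t|^{1/2}\}$.

**Theorem 1.** *Let $\eta>0$ and $M<\infty$ be arbitrary. The origin is regular if one of the following holds on $P_\eta(t)$ for all $t$ close to $0$:*

* (a) $|u_\theta|\le M|t|^{-1/2}$, *or $\|u_\theta(t)\|_{L^q(P_\eta(t))}\le M|t|^{-\frac12(1-\frac3q)}$ for some $q>3$;*
* (b) $|u_z|\le M|t|^{-1/2}$;
* (c) $u_r\ge -M|t|^{-1/2}$;
* (d) $|\omega_z|\le M|t|^{-1}$;
* (e) $|ru_\theta|\le\gamma(r|t|^{-1/2})$, *where $\gamma(\sigma)=o(|\log\sigma|^{-2})$ as $\sigma\to0$.*

Part (c) localizes Zhang's hypothesis to a thin paraboloid. Part (d) contains [5, Theorem 1.2] and assumes no bound on $u$ or $\nabla^2u$. Part (e) is scale invariant, and it neither contains nor follows from [10]. We do not claim regularity under the sole assumption that $\|ru_\theta\|_\infty$ is small.

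All five statements follow from one criterion.

**Theorem 2.** *Suppose that for every $\varepsilon>0$ there is $\eta>0$ such that, for all $t$ close to $0$ and all axisymmetric $f\in H^1_0(B_{1/2})$,*
$$\int_{P_\eta(t)}\frac{|u_\theta|}{r}f^2\,dx\le\varepsilon\int\Big(|\nabla f|^2+\frac{f^2}{|t|}\Big)dx.\tag{1.1}$$
*Then the origin is regular.*

### Method

We start from the idea of Li–Pan–Yang–Zeng–Zhang–Zhao [9] for flows outside a cone. There, rescaled vorticity components satisfy a critical system, and a Hardy inequality for the swirl closes its energy estimate with no restriction on the size of $u_r,u_z$.

We use the cylindrical unknowns of [4] and replace the cone by the paraboloid. Inside it, the stretching terms are absorbed by (1.1), a parabolic version of the form-boundedness condition of [8]. Outside it, the swirl is large, but it produces only a bounded amount of rescaled vorticity per unit length of the axis.

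The new difficulty is that the uncontrolled meridional flow could collect this vorticity from a long stretch of the axis and then move still faster. Section 5 excludes this by showing that almost all new vorticity stays near the axis. The selection of good balls there is in the spirit of Crippa–De Lellis [6].

## 2. Localization and similarity variables

We use the following consequence of partial regularity [5, Lemma 2.2].

> For $0\le R_1<R_2<1$ there are $R_1<R_-<R_+<R_2$ and $t_0<0$ such that $u$ and all its spatial derivatives are bounded on $\{R_-<|x|<R_+\}\times(t_0,0)$. Moreover, $ru_\theta$ is bounded on $B_{R_*}\times(t_0,0)$ for every $R_*<R_+$.

Assume (1.1) until Section 7, and take such an annulus inside $B_{1/2}$. Choose radial cutoffs $\chi,\chi_1\in C_c^\infty(B_{R_+};[0,1])$ with $\chi=1$ near $\overline{B_{R_-}}$ and $\chi_1=1$ near $\operatorname{supp}\chi$. The function
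$$\psi=r^{-2}\int_0^ru_z\,r'dr'\quad\text{satisfies}\quad u_re_r+u_ze_z=\operatorname{curl}(r\psi e_\theta),\qquad u_r=-r\psi_z.\tag{2.1}$$
On compact subannuli, $\psi$ and its spatial derivatives are bounded uniformly in time. Near the axis this follows from its definition. Elsewhere, integrate $\nabla(r^2\psi)=r(u_ze_r-u_re_z)$ along arcs starting on the axis.

Define the smooth, compactly supported quantities
$$b=\operatorname{curl}(\chi_1r\psi e_\theta),\quad W=\frac{b\cdot e_r}r,\quad V=\chi\frac{u_\theta}r,\quad \Gamma=r^2V,\quad J=-V_z,\quad \Omega=\chi\frac{\omega_\theta}r.$$
Subscripts on scalars denote derivatives. We have $|\Gamma|\le G$ for a constant $G$. With $D_t=\partial_t+b\cdot\nabla$ and $\mathcal L=\Delta+\frac2r\partial_r$, the standard axisymmetric equations give
$$(D_t-\mathcal L)V=-2WV+f_1,\qquad (D_t-\mathcal L)\Omega=(V^2)_z+f_2,\qquad \operatorname{curl}b=r\bar\Omega e_\theta,\tag{2.2}$$
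where $\bar\Omega=\Omega+f_3$. The errors $f_i$ are supported in the annulus, and they and their spatial derivatives are bounded uniformly in time.

Let $\zeta(t)e_z$ be any trajectory of $b$ on the axis. Set
$$\lambda=\sqrt{-2t}=e^{-s},\qquad y=(x-\zeta(t)e_z)/\lambda.$$
Replace $b$ by $\lambda(b-\dot\zeta e_z)$. Multiply $V,W$ by $\lambda^2$, multiply $\Omega,\bar\Omega,J,f_3$ by $\lambda^3$, and multiply $f_1,f_2$ by $\lambda^4,\lambda^5$ respectively. We keep the same names, and $(r,z)$ now refer to $y$.

Then $b(0,s)=0$ and $|V|\le G/r^2$. Put $\mathcal D=\partial_s+(b+y)\cdot\nabla$. From (2.2), its $z$-derivative and $\operatorname{div}b=0$ we obtain
$$\begin{aligned}(\mathcal D+3-\mathcal L)\Omega&=(V^2)_z+f_2=-2VJ+f_2,\\ (\mathcal D+3-\mathcal L)J&=r^{-1}(\Gamma_rW_z-\Gamma_zW_r)-\partial_zf_1,\\ \mathcal LW&=\bar\Omega_z.\end{aligned}\tag{2.3}$$
For large $s$, we have $\|f_i\|_{H^1}+\|f_i\|_{L^{3/2}}\le C\lambda$ and $\lambda\le1$.

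Apply (1.1) to $\chi_1f$ and rescale. For every $\varepsilon>0$ there is $\eta\in(0,1)$ such that, for large $s$ and axisymmetric $f$,
$$\int_{r<\eta}|V|f^2\le\varepsilon\|f\|_{H^1(\mathbb R^3)}^2.\tag{2.4}$$

Constants below may depend on $u$, but **never on the trajectory $\zeta$**. Integrals with no stated measure are with respect to $dy$.

## 3. The energy inequality

For $0<\delta\le1$, a *$\delta$-cutoff in a ball $U$* is an axisymmetric Lipschitz function $\varphi(y,s)\in[0,1]$, supported in $U$, such that almost everywhere
$$\mathcal D\varphi\le0,\qquad|\nabla\varphi|^2+|\varphi_r|/r\le\delta.$$
Write $\mu=(1+r)^{-4}$ and
$$\mathcal E=\lambda+\delta\int_U\big(\Omega^2+|\Omega|^{3/2}+J^2+\mu+W^2+|\nabla W|^2\big).$$

**Lemma 3.** *There are $\beta\in(0,1]$, $s_*$ and $C$ with the following property. Let $F=\Omega^2+|\Omega|^{3/2}+\beta J^2$. For every $\delta$-cutoff and almost every $s\ge s_*$,*
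$$\frac d{ds}\int\varphi^2F+\int\varphi^2F+\frac14\int\varphi^2|\nabla\Omega|^2\le C\int\varphi^2\mu+C\mathcal E.\tag{3.1}$$

*Proof.* Put $N(f)=\int\varphi^2(|\nabla f|^2+f^2)$.

**Basic inequalities.** Let $\Phi\ge0$ be smooth and convex with $\Phi'^2\le3\Phi\Phi''$. Integrate by parts. The term $\frac2r\partial_r$ gives a nonpositive contribution on the axis, plus $-4\int r^{-1}\varphi\varphi_r\Phi(f)$. Hence
$$\int\varphi^2\Phi'(f)\mathcal Lf\le-\frac12\int\varphi^2\Phi''(f)|\nabla f|^2+C\delta\int_U\Phi(f).\tag{3.2}$$
We use $\Phi=f^2$, and also $\Phi=(f^2+\nu)^{3/4}$ with $\nu\downarrow0$.

Let $p\in\{\frac32,2\}$, and suppose $(\mathcal D+3-\mathcal L)f=h+k$ with $\|k\|_p\le C\lambda$. Since $\operatorname{div}(b+y)=3$, the damping coefficient for $\int\varphi^2|f|^p$ is $3(p-1)\ge\frac32$. Using $\mathcal D\varphi\le0$ and Young's inequality for $k$, we get
$$\frac d{ds}\int\varphi^2|f|^p+\frac54\int\varphi^2|f|^p+\mathbf 1_{p=2}\int\varphi^2|\nabla f|^2\le p\int\varphi^2|f|^{p-2}fh+C\delta\int_U|f|^p+C\lambda.\tag{3.3}$$
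Inequality (3.2) also gives a Caccioppoli estimate:
$$\mathcal Lf=g_z\quad\Longrightarrow\quad\int\varphi^2|\nabla f|^2\le C\int\varphi^2g^2+C\delta\int_Uf^2.\tag{3.4}$$
Finally, (2.4) gives
$$\int_{r<\eta}|V|\varphi^2f^2\le2\varepsilon\Big(N(f)+\delta\int_Uf^2\Big).\tag{3.5}$$
Taking $\varepsilon=1$ and using $|V|\le G/r^2$, we also have $\int|V|\varphi^2f^2\le C(N(f)+\delta\int_Uf^2)$ over the whole space.

**The equation for $J$.** Applying (3.4) to $W$ and $W_z$ gives $N(W_z)\le CN(\Omega)+C\mathcal E$.

The function $H=W_r/r$ satisfies $rH_r+4H=\bar\Omega_z-W_{zz}$. Multiplying by $\varphi^2H$ and integrating gives
$$3\int\varphi^2H^2\le\int\varphi^2H(\bar\Omega_z-W_{zz})+\delta\int_UW_r^2.$$
Therefore
$$\int\varphi^2\frac{\Gamma^2}{r^2}|\nabla W|^2\le G^2\int\varphi^2H^2+G\int|V|\varphi^2W_z^2\le CN(\Omega)+C\mathcal E.$$
Since $\Gamma$ vanishes on the axis, integration by parts in $(r,z)$ gives
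$$\int\frac{\varphi^2J}r(\Gamma_rW_z-\Gamma_zW_r)=\int\frac\Gamma r\big(W_r(\varphi^2J)_z-W_z(\varphi^2J)_r\big).$$
By (3.3) and Young's inequality, there is $C_0\ge1$ such that
$$\frac d{ds}\int\varphi^2J^2+\frac54\int\varphi^2J^2+\frac12\int\varphi^2|\nabla J|^2\le C_0N(\Omega)+C\mathcal E.\tag{3.6}$$
Fix $\beta=1/(8C_0)$.

**The equation for $\Omega$.** Take a small $\varepsilon$ and the corresponding $\eta$. We estimate the source in (3.3) for both values of $p$.

On $r<\eta$ we have $\mu\ge1/16$. Both source integrands are therefore at most an absolute constant times $|V|\varphi^2(\Omega^2+J^2+\mu)$. We apply (3.5) with $f=\Omega$, $J$ and $\sqrt\mu$.

On $r>\eta$ we have $V^4\le C_\varepsilon\mu$. For $p=2$, integration by parts in $z$ gives
$$2\int_{r>\eta}\varphi^2\Omega(V^2)_z\le\frac12\int\varphi^2|\nabla\Omega|^2+C_\varepsilon\int\varphi^2\mu+C\mathcal E.$$
For $p=3/2$, we use $|VJ||\Omega|^{1/2}\le\varepsilon(J^2+\Omega^2)+C_\varepsilon V^4$.

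Add the two resulting inequalities to $\beta$ times (3.6). With an absolute constant $C'$,
$$\begin{aligned}&\frac d{ds}\int\varphi^2F+\frac54\int\varphi^2F+\frac12\int\varphi^2(|\nabla\Omega|^2+\beta|\nabla J|^2)\\&\qquad\le\frac18N(\Omega)+C'\varepsilon\big(N(\Omega)+N(J)\big)+C_\varepsilon\Big(\int\varphi^2\mu+\mathcal E\Big).\end{aligned}$$
Choosing $C'\varepsilon\le\beta/8$ proves (3.1). ∎

## 4. Estimates from the Biot–Savart law

For a ball $Q$ of radius $\rho_Q$ centred on the axis, set
$$p_Q=\int_{2Q}(r/\rho_Q)^{1/2}|\bar\Omega|^{3/2},\qquad m_Q=\int_{3Q}(\bar\Omega^2+|\nabla\bar\Omega|^2).$$
The weight in $p_Q$ reflects that vorticity close to the axis induces little velocity.

**Lemma 4.** *Let $R\ge2$, $K\ge1$ and $s\ge s_*$. Suppose $\int_{B_\varrho}F(s)\le K\varrho$ for all $\varrho\ge2R$. Then*
$$\int_{B_{12R}}(W^2+|\nabla W|^2)\le C_KR^{7/3}.\tag{4.1}$$
*There is also a number $c=c_R(s)$, continuous in $s$, such that*
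$$\|b-ce_z\|_{L^\infty(Q)}\le C\rho_Q^{2/5}p_Q^{2/5}m_Q^{1/5}+C_KR^{2/3}\log R\tag{4.2}$$
*for every ball $Q$ centred on the axis that meets $B_{12R}$ and has $1\le\rho_Q\le R$.*

*Proof.* For $\varrho\ge2R$ we have $\int_{B_\varrho}(\bar\Omega^2+|\bar\Omega|^{3/2})\le C_K\varrho$. Hölder's inequality on dyadic shells gives
$$\int_{|y'|>40R}|\bar\Omega(y')|\,|y'|^{-2}dy'\le C_KR^{-1/3}.\tag{4.3}$$

Up to a constant multiple of $e_z$, the field $b$ is the Biot–Savart integral of $r\bar\Omega e_\theta$. We use the known bound [12, 1]
$$|W(y)|\le C\int|\bar\Omega(y')|\,|y-y'|^{-2}dy'.\tag{4.4}$$
To check it, take $y=(r,0,z)$. The kernel for $4\pi rW$ is $(z-z')y_1'/d^3$, where $d=|y-y'|$. Pair each $y'$ having $y_1'>0$ with its reflection in $\{y_1'=0\}$, which is at distance $\bar d\ge y'_1$ from $y$. Then use $0\le d^{-3}-\bar d^{-3}\le6ry_1'/(d^3\bar d^2)$.

By the Hardy–Littlewood–Sobolev inequality, the part of (4.4) coming from $B_{40R}$ has $L^3$ norm at most $C_KR^{2/3}$. By (4.3), the remainder is at most $C_KR^{-1/3}$ on $B_{20R}$. Thus $\int_{B_{20R}}W^2\le C_KR^{7/3}$. Estimate (3.4), with a fixed radial cutoff, now gives (4.1).

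For (4.2), let $y\in Q\subset B_{14R}$ and split the vorticity into three parts.

*Outside $B_{40R}$.* By (4.3), the induced velocity has gradient at most $C_KR^{-1/3}$ on $B_{14R}$. Its value at $0$ is parallel to $e_z$. Define $ce_z$ as this value plus the additive constant in $b$.

*In $B_{40R}\setminus2Q$.* Here $r'\le2|y-y'|$ and $1\le|y-y'|\le54R$. By Hölder's inequality, the contribution is at most
$$C\int_{B_{40R}\setminus2Q}\frac{|\bar\Omega(y')|}{|y-y'|}dy'\le C_KR^{2/3}\log R.$$

*In $2Q$.* Put $d_\pm^2=(r\pm r')^2+(z-z')^2$. Then $\int_0^{2\pi}|y-y'|^{-2}d\theta'=2\pi/(d_-d_+)$ and $r'\le d_+$. Let $g=r|\bar\Omega|\mathbf 1_{2Q}$, and take norms with respect to $dr\,dz$ for the rest of this proof. The contribution is at most
$$C\iint\frac g{d_-}\,dr'dz'\le C\inf_{a>0}\big(a^{1/2}\|g\|_4+a^{-1/3}\|g\|_{3/2}\big)\le C\|g\|_{3/2}^{3/5}\|g\|_4^{2/5}.$$
By definition, $\|g\|_{3/2}^{3/2}\le\rho_Q^{1/2}p_Q$.

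Let $f$ be $\bar\Omega$ times a standard cutoff between $2Q$ and $3Q$. The planar Sobolev inequality and the identity $\int_0^\infty f^2dr=-2\int_0^\infty ff_r\,r\,dr$ give
$$\|g\|_4^2\le2\rho_Q\|rf^2\|_2\le C\rho_Q\|\nabla(rf^2)\|_1\le C\rho_Q\iint|f||\nabla f|\,r\,dr\,dz\le C\rho_Qm_Q.$$
This proves (4.2). ∎

## 5. The meridional flow is slow at large scales

Fix $S>s_*$ and put $I_s=[s-1,s]\cap[s_*,S]$. Define
$$X(R)=\frac1R\sup_{s_*\le s\le S}\Big(\int_{B_R}F(s)+\int_{I_s}\!\int_{B_R}|\nabla\Omega|^2\,dy\,d\sigma\Big),$$
$$Y(R)=\frac1R\sup_{s_*\le s\le S}\int_{I_s}\|b(\sigma)\|_{L^\infty(B_R)}\,d\sigma.$$

**Proposition 5.** *There are $K$ and $R_0$, independent of $S$ and $\zeta$, such that for all $R\ge R_0$,*
$$X(R)\le K,\qquad Y(R)\le\tfrac1{200}.\tag{5.1}$$

*Proof.* For fixed $S$, both $X(R)$ and $Y(R)$ tend to zero as $R\to\infty$. By downward induction on the radius, it therefore suffices to prove the following claim:

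> If $R\ge R_0$ and (5.1) holds at all radii $\ge2R$, then it holds at $R$.

Assume the hypothesis of the claim. By (4.1), every $\delta$-cutoff in $B_{12R}$ has
$$\mathcal E\le1+C_K\delta R^{7/3}.\tag{5.2}$$

**Step 1: the bound for $X(R)$.** Let $g(s)=\|b(s)\|_{L^\infty(B_{12R})}/(2R)$ for $s\le S$, and let $g=0$ afterwards. Then $\int_s^{s+1}g\,d\sigma\le6Y(12R)\le1$. Define
$$a(s)=2R\exp\int_s^{s+1}(1+s-\sigma)g(\sigma)\,d\sigma,\qquad\varphi_0=\min\{1,(2-|y|/a(s))_+\}.$$
We have $2R\le a<6R$ and $a'/a\le1-g$. In the region $a<|y|<2a$,
$$\mathcal D\log(|y|/a)\ge1-|b|/|y|-a'/a\ge0.$$
So $\varphi_0$ is an $R^{-2}$-cutoff in $B_{12R}$, equal to $1$ on $B_{2R}$.

For this cutoff, the right side of (3.1) is at most $CR+C_KR^{1/3}$. Also $\int F(s_*)\le C$. Integrating (3.1) gives
$$X(R)\le C_1+C_KR^{-2/3},$$
where $C_1$ does not depend on $K$. Fix $K=C_1+1$. Then $X(R)\le K$ for large $R$. From now on constants may depend on $K$.

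**Step 2: a scale at which most balls move slowly.** Fix $n\ge1$, and take $R$ large depending on $n$. Let $s_1\in[s_*,S]$ and $s_0=\max\{s_*,s_1-n\}$. With $c$ from Lemma 4, define on $[s_0,s_1]$
$$\xi=e^{s_0-s}y-e_z\int_{s_0}^se^{s_0-\sigma}c(\sigma)\,d\sigma.$$
Then $\mathcal D\xi=e^{s_0-s}(b-ce_z)$, so $|\mathcal D\xi|\le|b-ce_z|$.

For dyadic $\rho\in[R^{3/4},R^{7/8}]$ and $i\in\mathbb Z$, consider the ball
$$Q_i^\rho(s)=\{y:|\xi-i\rho e_z|<4\rho\}.$$
It is centred on the axis, and its radius $\rho'=4\rho e^{s-s_0}$ lies in $[1,R]$.

Let $\sum'$ denote the sum over those $i$ for which $Q_i^\rho(s)$ meets $B_{12R}$. There are at most $CR/\rho'$ of them. Their triples lie in $B_{16R}$ and have bounded overlap. Hence
$$\int_{s_0}^{s_1}{\sum}'\big(\rho'+m_{Q_i^\rho}\big)\,ds\le C_nR.$$
For every $r$, the geometric sum $\sum_\rho(r/\rho')^{1/2}\mathbf 1_{r<2\rho'}$ is bounded by an absolute constant. Thus, at each time,
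$$\sum_\rho{\sum}'p_{Q_i^\rho}\le C\int_{B_{16R}}|\bar\Omega|^{3/2}\le CR.$$
The number of available values of $\rho$ is comparable to $\log R$. So one of them satisfies
$$\int_{s_0}^{s_1}{\sum}'p_{Q_i^\rho}\,ds\le C_nR/\log R.$$

Fix this $\rho$ and drop the superscript. Set
$$\alpha_i(s)=\int_{s_0}^s\|b-ce_z\|_{L^\infty(Q_i(\sigma)\cap B_{12R})}\,d\sigma,$$
where the norm over the empty set is zero. By (4.2) and Hölder's inequality in $(i,s)$,
$$\sum_i\alpha_i(s_1)\le C_nR(\log R)^{-2/5}+C_nR^{1/4}R^{2/3}\log R\le C_nR(\log R)^{-2/5}.$$
Call $i$ *good* if $\alpha_i(s_1)\le\rho$, and *bad* otherwise. Then
$$\rho\cdot\#\{\text{bad }i\}\le C_nR(\log R)^{-2/5}.\tag{5.3}$$

**Step 3: little vorticity leaves the axis.** For good $i$, put
$$w_i=\min\Big\{1,\Big(\frac{|\xi-i\rho e_z|-\alpha_i(s)}\rho-2\Big)_+\Big\}.$$
This function vanishes where $|\xi-i\rho e_z|\le2\rho$ and equals $1$ outside $Q_i$. By the definition of $\alpha_i$, we have $\mathcal Dw_i\le0$ in $B_{12R}$. Also $|\nabla w_i|\le1/\rho$ and $|\partial_rw_i|\le r/\rho^2$. Therefore
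$$\varphi=\varphi_0\min_{i\text{ good}}w_i$$
is a $CR^{-3/2}$-cutoff in $B_{12R}$ on $[s_0,s_1]$; the minimum is locally finite. By (5.2), $\mathcal E\le CR^{5/6}$.

Every point with $r\le\rho$ satisfies $|\xi-i\rho e_z|\le2\rho$ for some $i$. So in $\{r\le\rho\}$ the cutoff vanishes outside the bad balls. By (5.3),
$$\int\varphi^2\mu\le C_n\rho\cdot\#\{\text{bad }i\}+CR\rho^{-2}\le C_nR(\log R)^{-2/5}.$$

At time $s_0$, the integral $\int\varphi^2F$ is at most $12KR$. If $s_0=s_*$, it is at most $C$. Moreover, $\varphi=1$ on $B_{2R}\cap\{r\ge4e^nR^{7/8}\}$. Integrating (3.1) from $s_0$ to $s_1$ therefore gives
$$\frac1R\int_{B_{2R}\cap\{r\ge4e^nR^{7/8}\}}F(s_1)\le Ce^{-n}+C_n(\log R)^{-2/5}.\tag{5.4}$$
This holds for every $s_1\in[s_*,S]$, and $C$ does not depend on $n$.

**Step 4: the bound for $Y(R)$.** In the rest of $B_{2R}$ we have $(r/R)^{1/2}\le C_nR^{-1/16}$. Combining this with (5.4), $X(2R)\le K$ and the bound on $f_3$, we obtain
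$$\sup_{s_*\le s\le S}\frac{p_{B_R}}R\le Ce^{-n}+C_n(\log R)^{-2/5}.$$
Since $b(0,s)=0$, we have $\|b\|_{L^\infty(B_R)}\le2\|b-ce_z\|_{L^\infty(B_R)}$. Apply (4.2) with $Q=B_R$, and use $\int_{I_s}m_{B_R}\,d\sigma\le CR$. This gives
$$Y(R)\le C\big(e^{-n}+C_n(\log R)^{-2/5}\big)^{2/5}+CR^{-1/3}\log R.$$
Choose first $n$ and then $R_0$ so that the right side is at most $1/200$ for $R\ge R_0$. Neither choice depends on $S$ or $\zeta$. ∎

## 6. Proof of Theorem 2

### The circulation vanishes at the parabolic scale

Let $G_R(s)=\sup_{r\le R}|\Gamma(\cdot,s)|$. This quantity does not depend on $\zeta$. We claim that
$$\lim_{s\to\infty}G_R(s)=0\quad\text{for every }R.\tag{6.1}$$
We use one-dimensional barriers shifted by the integrated drift, as in [14].

Take $R\ge R_0$ and $s_0\ge s_*$. Consider a point at time $s_0+1$ with $r\le R$. Choose the trajectory $\zeta$ so that this point has $z=0$. This is possible because the flow of $b$ maps the axis onto itself. Use the variables
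$$\hat y=e^{s_0-s}y,\qquad\tau=\tfrac12\big(1-e^{2(s_0-s)}\big)\in[0,\tau_1],\qquad\tau_1=\tfrac12(1-e^{-2}).$$
For this argument, let $(r,z)$ refer to $\hat y$. By (2.2),
$$\Gamma_\tau+\hat b\cdot\nabla\Gamma-\Gamma_{rr}+r^{-1}\Gamma_r-\Gamma_{zz}=O(e^{-2s_0}),\qquad\hat b=e^{s-s_0}b.\tag{6.2}$$
The cylinder $Z=\{r\le R,\ |z|\le R\}$ corresponds to a subset of $\{|y|<4R\}$. By Proposition 5,
$$\alpha(\tau):=\int_0^\tau\|\hat b\|_{L^\infty(Z)}\,d\tau'\le4R\,Y(4R)\le R/50.$$

Let $\kappa(\sigma,\tau)=\operatorname{erfc}(\sigma/\sqrt{4\tau})$, and define
$$\Psi=G_R(s_0)\big[1-\kappa(r+\alpha,\tau)\big]+G\sum_{\sigma\in\{r,z,-z\}}\kappa(R-\sigma-\alpha,\tau)+Ce^{-2s_0}\tau.$$
Each term except the last is a solution of the one-dimensional heat equation that increases in space, evaluated at $r+\alpha$ or $\pm z+\alpha$. Since $\alpha'\ge|\hat b|$ on $Z$ and $\Psi_r\ge0$, the function $\Psi$ is a supersolution of (6.2) in $Z\cap\{r>0\}$.

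Also $\Psi\ge|\Gamma|$ on the parabolic boundary, including the axis, where $\Gamma=0$. The maximum principle gives $|\Gamma|\le\Psi$.

Our point has $\tau=\tau_1$, $z=0$ and $r+\alpha\le R/e+R/50<0.4R$. Hence
$$G_R(s_0+1)\le\big(1-\kappa(0.4R,\tau_1)\big)G_R(s_0)+3G\kappa(0.6R,\tau_1)+Ce^{-2s_0}.$$
It follows that
$$\limsup_{s\to\infty}G_R(s)\le3G\,\frac{\kappa(0.6R,\tau_1)}{\kappa(0.4R,\tau_1)}.$$
The left side is nondecreasing in $R$, and the right side tends to $0$ as $R\to\infty$. This proves (6.1).

### Conclusion

Return to the variables $(y,s)$. By (6.1) and $|V|\le G/r^2$, we have $\sup_{r\ge\eta}|V|\to0$ for every $\eta>0$. So (2.4) improves: for every $\varepsilon>0$ and all large $s$,
$$\int_{\mathbb R^3}|V|f^2\le\varepsilon\|f\|_{H^1}^2.$$

Since $\Omega,J,W$ have compact support, (3.3) and (3.6) hold with $\varphi\equiv1$ and $\mathcal E=\lambda$. Bound the source for $\Omega^2$ by $2\int|V|(\Omega^2+J^2)$. For $A=\int(\Omega^2+\beta J^2)$ and large $s$, we obtain
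$$A'+A+\tfrac14\|\nabla\Omega\|_2^2\le Ce^{-s}.$$
Thus $\int^\infty e^{s/2}\|\Omega\|_{H^1}^2\,ds<\infty$.

The kernel in (4.4) belongs to $L^{6/5}+L^2$, so $\|W\|_\infty\le C\|\bar\Omega\|_{H^1}$. Therefore $\int^\infty\|W\|_\infty\,ds<\infty$. In the original variables this says
$$\int^0\|W(t)\|_\infty\,dt<\infty.$$

The maximum principle for the first equation in (2.2) now shows that $V$ is bounded up to $t=0$. It applies on the axis because $\mathcal L$ is the axisymmetric Laplacian of $\mathbb R^5$. Testing the second equation in (2.2) with $\Omega^3$ gives
$$\frac d{dt}\int\Omega^4dx\le C\int\big(V^4\Omega^2+|f_2||\Omega|^3\big)dx\le C\Big(1+\int\Omega^4dx\Big).$$
So $\operatorname{curl}b$ is bounded in $L^4$ and has fixed compact support. By the Biot–Savart law, $b$ is bounded. Since $u=b+rVe_\theta$ in $B_{R_-}$, the origin is regular. ∎

## 7. Proof of Theorem 1

We work in the original variables and verify (1.1) in each case. We may decrease $\eta$, so assume $\eta\le1$. By the lemma quoted in Section 2, $|ru_\theta|\le C$ in $B_{3/4}$ for $t$ close to $0$.

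**Case (e).** Rescale to $|t|=1$. Then (1.1) follows from Leray's planar Hardy inequality, integrated in $z$:
$$\int_{r<1/2}\frac{f^2}{r^2\log^2r}\,dx\le C\|f\|_{H^1}^2.$$

**A sufficient condition.** Write $Z_\ell(z_0)=\{r<\ell,\ |z-z_0|<\ell\}$. Suppose that for some $q>3$ and $\eta'>0$, and all $t$ close to $0$,
$$\sup_{|z_0|\le1/2}\ell^{1-3/q}\|u_\theta(t)\|_{L^q(Z_\ell(z_0))}\le C,\qquad\ell=\eta'|t|^{1/2}.\tag{7.1}$$
We show that (1.1) follows.

Two integrations by parts in $r$ and the Sobolev inequality give
$$\int\frac{f^4}r\,dx\le4\|f\|_6^3\|\nabla f\|_2,\qquad\int\frac{|f|^3}{r^{3/2}}\,dx\le6\|\nabla f\|_2\Big(\int\frac{f^4}r\,dx\Big)^{1/2}\le C\|\nabla f\|_2^3.$$
Rescale to $\ell=1$. For $\sigma<1$, Hölder's inequality and a cutoff give
$$\int_{Z_1\cap\{r<\sigma\}}\frac{|u_\theta|}rf^2dx\le\|u_\theta\|_{L^3(Z_1\cap\{r<\sigma\})}\|f^2/r\|_{L^{3/2}(Z_1)}\le C\sigma^{\frac23-\frac2q}\|f\|_{H^1(Z_2)}^2.$$
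Sum over cylinders along the axis and take $\sigma$ small. This proves (1.1).

**Case (a).** Condition (7.1) is immediate.

**Case (d).** We have $|ru_\theta|=\big|\int_0^r\omega_z\,r'dr'\big|\le Mr^2/(2|t|)$ on $P_\eta(t)$. So (a) holds.

**Case (c).** Arrange that $\eta M\le1$. Choose a sphere $|x|=R_*\in(\frac12,\frac34)$ inside a regular annulus. The function $ru_\theta$ is annihilated by
$$\partial_t+u_r\partial_r+u_z\partial_z-\partial_r^2+r^{-1}\partial_r-\partial_z^2.$$
On $P_\eta(t)$ we have $u_r+1/r\ge0$, so $Ar|t|^{-1/2}$ is a supersolution there for every $A>0$. For large $A$ it dominates $|ru_\theta|$ on the axis, on $r=\eta|t|^{1/2}$, on $|x|=R_*$, and at a fixed initial time. Hence $|u_\theta|\le A|t|^{-1/2}$ on $P_\eta(t)\cap B_{R_*}$, which gives (7.1).

**Case (b).** Fix $t_1$ close to $0$ and $|z_0|\le\frac12$, and put $\ell=\frac\eta2|t_1|^{1/2}$. The cylinder $Z_{2\ell}(z_0)\times(t_1-\ell^2,t_1]$ lies in the paraboloid. Rescale it to $\ell=1$. Then $|u_z|\le M$ in the cylinder, and $|\psi|\le M$ by (2.1).

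Let $v=u_\theta$. Let $\vartheta\in[0,1]$ be a smooth axisymmetric cutoff that vanishes near the parabolic boundary and equals $1$ on $Z_1$ at the final time. Since $u_r=-r\psi_z$, the swirl equation is
$$v_t-r\psi_zv_r+u_zv_z=(\Delta-r^{-2})v+\psi_zv.$$
Testing it with $4\vartheta^6v^3$ gives
$$\begin{aligned}&\frac d{dt}\int\vartheta^6v^4dx+\int\vartheta^6\Big(3|\nabla v^2|^2+\frac{4v^4}{r^2}\Big)dx\\&\qquad=\int v^4(\partial_t+\Delta+u_z\partial_z)\vartheta^6\,dx+\int\psi_zv^4\big(4\vartheta^6-r\partial_r\vartheta^6\big)dx.\end{aligned}$$
Integrate the last term by parts in $z$. The right side is then at most
$$\int\vartheta^6|\nabla v^2|^2dx+C_M\int\vartheta^4v^4dx.$$
Now $\vartheta^4v^4=(\vartheta^6v^4/r^2)^{2/3}|rv|^{4/3}$, and $rv$ is bounded. By Young's inequality,
$$C_M\int\vartheta^4v^4dx\le\int\vartheta^6\frac{v^4}{r^2}dx+C.$$
Hence $\frac d{dt}\int\vartheta^6v^4dx\le C$, uniformly in $t_1$ and $z_0$. This is (7.1) with $q=4$.

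In every case (1.1) holds, and Theorem 2 applies. ∎
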